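\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{ques}[teo]{Question}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Riesz transforms and rectifiability at zero density]
{H\"older continuity of the Riesz transform\\ and rectifiability at zero density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1<s<d$ be a real number with $\min(s,d-s)\le3$, and let $0<\alpha\le1$. We prove that a measure with $s$-growth in $\R^d$ whose $s$-dimensional Riesz transform is $\alpha$-H\"older on its support is the sum of a $\lceil s\rceil$-rectifiable measure and a measure of dimension at least $s+\alpha$. No density is assumed to be positive, and the threshold $s+\alpha$ is sharp. In particular, in this range, reflectionless measures are rectifiable on every set of Hausdorff dimension less than $s+1$.
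\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the geometric information carried by the Riesz transform of a measure at points where the density of the measure vanishes.

For $0<s<d$ put $K^s(x)=x/|x|^{s+1}$, $x\in\R^d$, and write $R^s\mu=K^s*\mu$ when the convolution makes sense. A Borel measure $\mu$ has {\em $s$-growth} if $\mu(B(x,r))\le Cr^s$ for all balls. If $\mu$ is finite and has $s$-growth, the pairing
$$\langle R^s\mu,X\rangle_\mu:=\frac12\iint K^s(x-y)\cdot\big(X(x)-X(y)\big)\,d\mu(x)\,d\mu(y)$$
converges absolutely for every bounded Lipschitz vector field $X$.

\begin{defi}
Let $\Omega\subset\R^d$ be open and $0<\alpha\le1$. We say that $R^s\mu$ is {\em $\alpha$-H\"older on the support of $\mu$ in $\Omega$} if there is $g:\Omega\to\R^d$, with finite H\"older seminorm $[g]_\alpha$, such that
\begin{equation}\label{eq}
\langle R^s\mu,X\rangle_\mu=\int g\cdot X\,d\mu
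\end{equation}
for all Lipschitz $X$ with compact support in $\Omega$.
\end{defi}

We call $\mu$ {\em $k$-rectifiable} if it is carried by countably many $k$-dimensional $C^1$ submanifolds. We say that $\mu$ has {\em dimension at least $\sigma$} if it vanishes on Borel sets of Hausdorff dimension less than $\sigma$.

For an integer $n$, David and Semmes \cite{DS} asked whether an $n$-dimensional Ahlfors--David regular measure with $L^2$ bounded Riesz transform is uniformly rectifiable. Mas and Tolsa \cite{MT} showed that this is so when the $\rho$-variation of the Riesz transform is bounded. The question itself was answered in \cite{MMV} for $n=1$, in \cite{NTV} for $n=d-1$, and in the recent preprint \cite{OA} for the remaining $n$. For arbitrary measures, $L^2$ boundedness is characterized in \cite{DT} for $s=d-1$ and in \cite{JNRT} for $d-1<s<d$.

Mas and Tolsa also asked whether, for an arbitrary non-atomic measure, the Riesz transform controls its own variation. What stands in the way is the possibility that contributions from different scales cancel exactly. Following Jaye and Nazarov \cite{JN}, a measure $\mu$ with $s$-growth is {\em reflectionless} if its restrictions $\mu_N$ to $B(0,N)$ satisfy $\langle R^s\mu_N,X\rangle_{\mu_N}\to0$ for every compactly supported Lipschitz $X$ with $\int X\,d\mu=0$.

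\begin{ques}[\cite{JN}, \cite{To3}]\label{q}
Is every reflectionless measure a multiple of Hausdorff measure on an $s$-plane (and thus zero, if $s$ is not an integer)?
\end{ques}

Positive answers are available for $s\le1$ and for $s>d-1$; see \cite{PT,To3,JN}. In between, the support is known to be nowhere dense \cite{JN}, and flatness is proved in \cite{CLL} under additional conditions at infinity. Points of zero density are a basic difficulty. The rectifiability theorems for Riesz transforms, including those for principal values \cite{MP,To1}, concern the set where the upper density is positive. As pointed out in \cite{To2}, it is not known whether a reflectionless measure can charge its set of zero density.

Our result is the following.

\begin{teo}\label{intro}
Let $1<s<d$ with $\min(s,d-s)\le3$, let $k=\lceil s\rceil$, and let $0<\alpha\le1$. Let $\mu$ be a finite measure with $s$-growth in $\R^d$ such that $R^s\mu$ is $\alpha$-H\"older on the support of $\mu$ in $\Omega$. Then $\mu|_\Omega$ is the sum of a $k$-rectifiable measure and a measure of dimension at least $s+\alpha$. Moreover, $\mu|_\Omega$ has dimension at least $\min(k,s+\alpha)$.
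\end{teo}

The threshold cannot be raised. If $\alpha<1$, every finite measure with $(s+\alpha)$-growth has $R^s\mu\in C^\alpha(\R^d)$, and this applies to purely unrectifiable self-similar measures of dimension $s+\alpha<d$. Likewise, any growth exponent larger than $s+1$ makes $R^s\mu$ Lipschitz. So, below the dimension at which H\"older continuity is automatic, it forces rectifiability. The restriction on $s$ is void if $d\le6$, and also if $d=7$ and $s$ is an integer.

If $\mu$ is reflectionless, then $\mu_{2N}$ satisfies \eqref{eq} in $B(0,N)$ with the Lipschitz function $g(x)=c-\int_{|y|\ge2N}(K^s(x-y)-K^s(-y))\,d\mu(y)$, for some $c\in\R^d$. Hence:

\begin{coro}\label{cor}
Let $1<s<d$ with $\min(s,d-s)\le3$. A reflectionless measure has dimension at least $\lceil s\rceil$, and its restriction to any Borel set of Hausdorff dimension less than $s+1$ is $\lceil s\rceil$-rectifiable. In particular, if $s=n$ is an integer, its restriction to the set of zero $n$-density has dimension at least $n+1$.
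\end{coro}

This does not settle Question \ref{q} or the question of Mas and Tolsa. We obtain rectifiability and not flatness, a part of dimension at least $s+1$ is not excluded, and the case $\min(s,d-s)>3$ is not covered.

The proof uses no maximum principle. To study $\mu$ in dimension $\sigma$, we test $R^s\mu$ against a second Riesz transform $R^t\mu$, with $s+t=2\sigma$. The resulting cubic form is positive, and it measures how far $\mu$ is from being a $\sigma$-dimensional cone at each of its points. It takes the place of Melnikov's symmetrization in \cite{MMV}. The quadratic form behind it is modelled on Weiss's monotonicity formula \cite{W}, and we find its sign by a Mellin transform computation of the kind used for weighted positivity in \cite{Ei}. We then increase $\sigma$ in small steps, keeping the Wolff energy finite. This can only fail at $\sigma=k$, through a nearly flat ball, and such a ball contains a rectifiable piece by the Reifenberg theorems of \cite{NV,ENV}. The blow-up arguments are in the spirit of \cite{JN,JNRT,JNT}.

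We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on the fixed parameters, and $A\approx B$ if also $B\lesssim A$. Balls are open.

\section{Preliminaries}

\subsection{The main theorem}
Let $s,k,\alpha$ be as in Theorem \ref{intro}. By enlarging the ambient space we may assume that $d>s+2$, still with $\min(s,d-s)\le3$. Fix $\delta>0$ so small that
$$s-2\delta>1,\qquad s-\delta>k-1,\qquad \sigma_1:=s+\alpha-4\delta>s,$$
and also $\sigma_1>k$ if $s+\alpha>k$. Put $I=[s-\delta,\sigma_1]$. The only integer that can belong to $I$ is $k$. For $\sigma\in I$ we always write $t=2\sigma-s$, so that $1<t<s+2$. Implicit constants may depend on $d,s,\alpha,\delta$, but not on $\sigma\in I$.

Let $\mu=\mu^r+\mu^u$ be the decomposition into a $k$-rectifiable measure and a measure which vanishes on $k$-rectifiable sets.

\begin{teo}[Main Theorem]\label{main}
Let $\mu$ be as in Theorem \ref{intro}. As $r\to0$:
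\begin{itemize}
\item[$(a)$] if $\sigma\in I$ and $\sigma<k$, then $\mu(B(x,r))=O(r^\sigma)$ for $\mu$-a.e.\ $x\in\Omega$;
\item[$(b)$] if $k\in I$, then $\mu(B(x,r))=O(r^{s+\alpha-5\delta})$ for $\mu^u$-a.e.\ $x\in\Omega$.
\end{itemize}
\end{teo}

Since $\delta$ is arbitrarily small, Theorem \ref{intro} follows by the mass distribution principle. Section \ref{s3} contains the positivity estimate. Part $(a)$ is proved in Section \ref{s4}, nearly flat balls are treated in Section \ref{s5}, and part $(b)$ is proved in Section \ref{s6}.

\subsection{Densities and heavy balls}
For a finite measure $\nu$ set
$$\theta^\sigma_\nu(x,r)=\frac{\nu(B(x,r))}{r^\sigma},\qquad e_\sigma(r)=\|\theta_\nu^\sigma(\cdot,r)\|_{L^2(\nu)},\qquad W_\sigma(\nu)=\int_0^1e_\sigma(r)^2\,\frac{dr}r,$$
and $\widetilde e_\sigma(\ve)=\int_0^\infty\min(r/\ve,\ve/r)^\delta e_\sigma(r)\,dr/r$. Note that $e_\sigma(r)\lesssim e_\sigma(r')$ for $r\le r'\le2r$. If $\omega$ decreases to $0$, Minkowski's inequality gives
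\begin{equation}\label{mink}
\Big\|\int\omega(|\cdot-y|)\,d\nu(y)\Big\|_{L^2(\nu)}\le\int_0^\infty r^\sigma e_\sigma(r)\,|d\omega(r)|.
\end{equation}
Thus a bound on $W_\sigma(\nu)$ and on the mass of $\nu$ makes $|x-y|^{-u}$ uniformly integrable with respect to $\nu\times\nu$, for each $u<\sigma$.

Define
$$w_\nu(x,r)=1+\int_r^\infty\theta^{s+\alpha}_\nu(x,\rho)\,\frac{d\rho}\rho
=1+\frac1{s+\alpha}\int\frac{d\nu(y)}{\max(r,|x-y|)^{s+\alpha}}.$$
Then $w_\nu(y,r')\approx w_\nu(x,r)$ if $|x-y|\le r\approx r'$. We call $B(x,r)$ {\em heavy} for $\nu$ if $\theta^{s+\alpha}_\nu(x,r)\ge\delta\,w_\nu(x,r)$. In that case
\begin{equation}\label{doub}
\nu(B(x,Mr))\lesssim M^{s+\alpha}\,\nu(B(x,r))\quad\text{for }M\ge1.
\end{equation}
We write $\nu_{x,r}(E)=\nu(x+rE)/\nu(B(x,r))$. A measure is {\em flat} if it equals $c\HH^k|_L$ for some $c>0$ and some $k$-plane $L$.

\begin{defi}
$\CC(A)$ is the class of measures $\mu$ on $B(0,4)$ which have $s$-growth (with any constant), satisfy $\mu(B(0,1))=1$ and $\mu(\R^d)\le A$, and satisfy \eqref{eq} in $B(0,3)$ with $[g]_\alpha\le A$.
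\end{defi}

\begin{lema}\label{resc}
Let $\mu$ be finite with $s$-growth and satisfy \eqref{eq} in $B(x,3r)$. If $[g]_\alpha\le\Lambda$ and $w_\mu(x,r)\le\Lambda\theta^{s+\alpha}_\mu(x,r)$, then $\mu_{x,r}|_{B(0,4)}\in\CC(A)$ with $A=A(\Lambda)$.
\end{lema}
\begin{proof}
The Riesz transform of $\mu|_{B(x,4r)^c}$ has $\alpha$-H\"older seminorm $\lesssim w_\mu(x,r)$ on $B(x,3r)$. The rescaling divides H\"older seminorms by $\theta^{s+\alpha}_\mu(x,r)$, and $w_\mu\ge1$. The mass is bounded as in \eqref{doub}.
\end{proof}

\subsection{The $\beta$ coefficients}
Set
$$\beta_\nu(x,r)^2=\inf_L\frac1{r^{k}}\int_{B(x,r)}\frac{\dist(y,L)^2}{r^2}\,d\nu(y),$$
the infimum being over $k$-planes. We need two cases of the quantitative Reifenberg theorem of Edelen, Naber and Valtorta \cite{ENV}; see also \cite{NV} for the second.

\begin{teo}\label{reif}
Let $\nu$ be a finite measure on $B(0,2)$ such that $\int_0^4\beta_\nu(x,r)^2\,dr/r\le M$ for $\nu$-a.e.\ $x$.
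\begin{itemize}
\item[$(a)$] There is a $k$-rectifiable set $E$ with $\nu(\R^d\setminus E)\lesssim M$.
\item[$(b)$] If $M\le1$ and $\nu=\sum_i\rho_i^k\delta_{z_i}$, where $\rho_i\le1$ and the balls $B(z_i,\rho_i)$ are disjoint, then $\sum_i\rho_i^k\lesssim1$.
\end{itemize}
\end{teo}

\section{If $\nu$ is a smooth positive measure, then $\int R^s\nu\cdot R^t\nu\,d\nu$\\ controls its distance to cones}\label{s3}

We call a signed measure {\em smooth} if it has a $C_c^\infty$ density. For a signed measure $\lambda$ put
$$\Delta_x\psi=\int\big(\sigma\psi(z)+(z-x)\cdot\nabla\psi(z)\big)\,d\lambda(z),\qquad D_{\sigma,\lambda}(x,r)=r^{-\sigma}\sup_\psi|\Delta_x\psi|.$$
The supremum is over $\psi\in C_c^\infty(B(x,3r))$ with $|\nabla^j\psi|\le r^{-j}$ for $0\le j\le2d$. So $D_{\sigma,\lambda}(x,\cdot)\equiv0$ exactly when $\lambda$ is homogeneous of dimension $\sigma$ about $x$. Since $D$ is a supremum of continuous functions of $(\sigma,\lambda,x,r)$, the integrals $\int\!\int_0^{r_1}D_{\sigma,\nu}^2\,\frac{dr}r\,d\nu$ are lower semicontinuous in $\sigma$ and under weak convergence of positive measures $\nu$.

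Let $a=\max(s,t)$, $b=\min(s,t)$, and
$$\gamma=\sigma-a+1=b+1-\sigma\in(0,1].$$
With $U_\lambda=|\cdot|^{1-a}*\lambda$, consider the quadratic form
\begin{equation}\label{Q}
Q_x(\lambda)=\int\frac{\gamma\,(U_\lambda(y)-U_\lambda(x))-(y-x)\cdot\nabla U_\lambda(y)}{|y-x|^{b+1}}\,d\lambda(y).
\end{equation}
Let $\nu$ be smooth. When $Q_x(\nu)$ is integrated against $d\nu(x)$, the term $U_\nu(y)-U_\nu(x)$ drops out by antisymmetry. As $\nabla U_\nu=-(a-1)R^a\nu$, we get
\begin{equation}\label{QJ}
\int Q_x(\nu)\,d\nu(x)=(a-1)J_\sigma(\nu),\qquad J_\sigma(\nu):=\int R^s\nu\cdot R^t\nu\,d\nu.
\end{equation}

The next lemma is the only place where $\min(s,d-s)\le3$ is used.

\begin{lema}\label{pos}
For $\sigma\in I$, $x\in\R^d$ and every smooth signed $\lambda$,
$$\int_0^\infty D_{\sigma,\lambda}(x,r)^2\,\frac{dr}r\lesssim Q_x(\lambda).$$
Hence $\int\!\int_0^\infty D_{\sigma,\nu}^2\,\frac{dr}r\,d\nu\lesssim J_\sigma(\nu)$ for smooth $\nu\ge0$.
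\end{lema}

\begin{proof}
By continuity of $Q_x(\lambda)$ in $\sigma$ and Fatou's lemma, we may assume $\gamma<1$. Take $x=0$. On the cylinder $\R\times S^{d-1}$ define
$$f(\tau,\omega)=e^{(d-\sigma)\tau}\lambda(e^\tau\omega),\qquad u(\tau,\omega)=e^{-\gamma\tau}\big(U_\lambda(e^\tau\omega)-U_\lambda(0)\big).$$
Both decay exponentially with all their derivatives, and $Q_0(\lambda)=-\int f\,\partial_\tau u$.

Take the Fourier transform in $\tau$, and let $\widehat f_l,\widehat u_l$ be the components of degree $l$ in spherical harmonics. By the classical formula for the Riesz potential of a power of $|x|$ times a spherical harmonic, $\widehat u_l(\xi)=m_l(\gamma+i\xi)\widehat f_l(\xi)$, where
$$m_l(z)=\frac{\pi^{d/2}\,\Gamma(\frac{d+1-a}2)}{\Gamma(\frac{a-1}2)}\cdot
\frac{\Gamma(\frac{l-z}2)\,\Gamma(\frac{l+z+a-1}2)}{\Gamma(\frac{l+z+d}2)\,\Gamma(\frac{l-z+d+1-a}2)}.$$
(This is the Mellin multiplier of $\lambda\mapsto U_\lambda$ for $1-a<\operatorname{Re}z<0$. Moving to $\operatorname{Re}z=\gamma$ crosses only the pole of $m_0$ at $0$, which accounts for $U_\lambda(0)$.) By Plancherel's theorem,
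$$Q_0(\lambda)=\sum_l\int\xi\,\operatorname{Im}m_l(\gamma+i\xi)\,\|\widehat f_l(\xi)\|^2\,d\xi.$$

The multiplier here is even in $\xi$, so let $y=\xi/2>0$. Put
$$p=\frac{l-\gamma}2\ge-\frac12,\qquad c=\frac{b+1}2>1,\qquad m=\frac{d+1-a}2>\frac12.$$
Our assumption on $s$ gives $c\le2$ or $m\le2$. Let $\mathsf A(v)=\operatorname{Im}\log\Gamma(v+iy)$ and $\vartheta(v)=\arg(v+iy)\in(0,\pi)$, so that $\mathsf A(v+1)-\mathsf A(v)=\vartheta(v)$. An argument of $m_l(\gamma+i\xi)$ is
$$\Phi(c,m)=\mathsf A(p+c)+\mathsf A(p+m)-\mathsf A(p)-\mathsf A(p+c+m).$$
The function $\mathsf A'(v)=\sum_{j\ge0}y/((v+j)^2+y^2)$ decreases for $v\ge0$. Therefore the symmetric function $\Phi$ increases in each variable on $[1/2,\infty)^2$. On the one hand,
$$\Phi(c,m)\ge\Phi(1,m)=\vartheta(p)-\vartheta(p+m)\gtrsim\frac y{(1+l+y)^2}.$$
On the other hand, $\vartheta(p)+\vartheta(p+1)\le\vartheta(-\frac12)+\vartheta(\frac12)=\pi$. So, with $m'=\max(c,m)$,
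$$\pi-\Phi(c,m)\ge\pi-\Phi(2,m')\ge\vartheta(p+m')\gtrsim\frac y{1+l+y}.$$
Also $p+m\ge(d-s-2)/2>0$, so Stirling's formula gives $|m_l(\gamma+i\xi)|\gtrsim(1+l+y)^{-2m}$. Altogether,
$$\xi\,\operatorname{Im}m_l(\gamma+i\xi)\gtrsim\xi^2(1+l+|\xi|)^{-4d}.$$

Consequently $\partial_\tau f=(1-\Delta)^df_0$ with $\|f_0\|_2^2\lesssim Q_0(\lambda)$, where $\Delta$ is the Laplacian of the cylinder. For $\psi$ admissible at scale $r$ we have $\Delta_0\psi=-\int e^{\sigma\tau}\psi(e^\tau\omega)\,\partial_\tau f$. Integration by parts gives
$$D_{\sigma,\lambda}(0,r)\lesssim\int_{-\infty}^{\log3r}(e^\tau/r)^\sigma\,\|f_0(\tau,\cdot)\|_{L^2(S^{d-1})}\,d\tau,$$
and Young's inequality finishes the proof.
\end{proof}

Fix a smooth radially nonincreasing $\phi$ with $\mathbf 1_{B(0,1)}\le\phi\le\mathbf 1_{B(0,2)}$.

\begin{lema}\label{beta}
For every finite measure $\nu\ge0$ and $r>0$,
$$\int\beta_\nu(x,r)^2\,\theta^k_\nu(x,r)\,d\nu(x)\lesssim\int D_{k,\nu}(x,r)^2\,d\nu(x).$$
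\end{lema}

\begin{proof}
By scaling take $r=1$, and write $D(x)$, $\theta(x)$, $\beta(x)$. Let $G=\int\phi(z-x)\,d\nu(z)\ge\theta(x)$. The matrix $S=-\int(z-x)\otimes\nabla\phi(z-x)\,d\nu(z)$ is symmetric and nonnegative, and $\operatorname{tr}S=kG+O(D(x))$. For $y\in B(x,1)$, apply $\Delta_x-\Delta_y$ to the components of $(z-x)\phi(z-x)$. This gives
$$|(G\,\mathrm{Id}-S)(y-x)|\lesssim D(x)+D(y).$$
If $D(x)/\theta(x)$ is small enough, then $\operatorname{tr}S\le(k+\frac12)G$, so all but $k$ eigenvalues of $G\,\mathrm{Id}-S$ are at least $G/(2k+2)$. Hence there is a $k$-plane $L_x\ni x$ with
$$\theta(x)\dist(y,L_x)\lesssim D(x)+D(y)\quad\text{for }y\in B(x,1).$$
If $D(x)\gtrsim\theta(x)$, this is trivial. Therefore
$$\beta(x)^2\theta(x)\lesssim D(x)^2+\theta(x)^{-1}\int_{B(x,1)}D^2\,d\nu.$$
Integrate in $x$ and use $\int_{B(y,1)}\theta(x)^{-1}d\nu(x)\lesssim1$, which follows by covering $B(y,1)$ with boundedly many sets of diameter less than $1$.
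\end{proof}

\section{If $\mu\in\CC(A)$, then its Wolff energies\\ of dimension less than $k$ are bounded}\label{s4}

In this section and the next, implicit constants may also depend on $A$. Fix $\chi(x)=(4-|x|^2)_+^N$ with $N\ge2+2(s+1)/\delta$. Our goal is the following.

\begin{propo}\label{apriori}
Let $\sigma\in I$, $\sigma<k$. Then $W_\sigma(\chi\mu)\le C(A,\sigma)$ for all $\mu\in\CC(A)$.
\end{propo}

This implies Theorem \ref{main}$(a)$. Indeed, Lemma \ref{resc} applies, with some $\Lambda$, to every small ball centered in $\Omega\cap\supp\mu$. So $\int_0^1\theta^\sigma_\mu(x,r)^2\,dr/r<\infty$ for $\mu$-a.e.\ $x\in\Omega$.

\subsection{Localization}
Let $\mu\in\CC(A)$ and $\nu=\chi\mu$. Put $\kappa=\alpha-3\delta$ and
$$h(x)=1+\int|x-y|^{2\delta-s}\,d\nu(y).$$

\begin{lema}\label{loc}
There is $F:B(0,2)\to\R^d$ such that $\langle R^s\nu,X\rangle_\nu=\int F\cdot X\,d\nu$ for all Lipschitz $X$, and
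$$|F(x)-F(z)|\lesssim|x-z|^\kappa\big(h(x)+h(z)+\|h\|_{L^2(\nu)}\big).$$
\end{lema}

\begin{proof}
Applying \eqref{eq} to $\chi^2X$, we obtain the identity with $F=\chi g+G$, where
$$G(x)=\int K^s(x-y)\big(\chi(y)-\chi(x)\big)\,d\mu(y).$$
For $x,y\in B(0,4)$ we have
\begin{equation}\label{chi}
\begin{split}
|\nabla\chi(x)|&\lesssim|x-y|^{-\delta}\chi(y)+|x-y|^s,\\
|\chi(x)-\chi(y)|&\lesssim|x-y|^{1-\delta}\chi(y)+|x-y|^{s+1}.
\end{split}
\end{equation}
For the first bound, distinguish whether or not $4-|x|^2\ge C|x-y|^\delta$, with $C$ large. The second follows by integration.

Let $\rho=|x-z|$. If $|x-y|\le2\rho$, the integrand of $G(x)$ is $\lesssim\rho^{1-3\delta}(|x-y|^{2\delta-s}\chi(y)+1)$, and similarly for $G(z)$. If $|x-y|>2\rho$, the two integrands differ by $\lesssim\rho\,(|x-y|^{-s-\delta}\chi(y)+1)$. Thus
$$|G(x)-G(z)|\lesssim\rho^{1-3\delta}(h(x)+h(z)),\qquad|G|\lesssim h.$$
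Taking $X$ constant gives $\int F\,d\nu=0$. Since $\int\chi\,d\nu\gtrsim1$, it follows that $\sup_{B(0,2)}|g|\lesssim\|h\|_{L^2(\nu)}$. This bounds the H\"older seminorm of $\chi g$.
\end{proof}

\subsection{An upper estimate for $J_\sigma$}
Let $\varphi_\ve\ge0$ be a radial mollifier supported in $B(0,\ve)$. Put $\nu_\ve=\nu*\varphi_\ve$ and $K^t_\ve=K^t*\varphi_\ve*\varphi_\ve$.

\begin{lema}\label{upper}
For $\sigma\in I$ and $0<\ve<1$,
\begin{gather}
\big|J_\sigma(\nu_\ve)-\langle R^s\nu,K^t_\ve*\nu\rangle_\nu\big|\lesssim\widetilde e_\sigma(\ve)^2,\label{comm}\\
J_\sigma(\nu_\ve)\lesssim\Big(1+\int_0^1r^\delta e_\sigma(r)\,\frac{dr}r\Big)^2+\widetilde e_\sigma(\ve)^2.\label{U}
\end{gather}
\end{lema}

\begin{proof}
Let $X=R^t\nu_\ve$ and
$$H(x)=\int\frac{d\nu(z)}{(|x-z|+\ve)^{t+1}},\qquad V(x)=\int\frac{\min(|x-y|,\ve)^2}{|x-y|^{s+1}}\,d\nu(y).$$
If $|x'-x|,|y'-y|\le\ve$, then $|X(x')-X(y')|\lesssim|x'-y'|(H(x)+H(y))$. The difference in \eqref{comm} is half the integral, against $d\nu(x)\,d\nu(y)$, of
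$$\iint\big(K^s(x-y+p-q)-K^s(x-y)\big)\cdot\big(X(x+p)-X(y+q)\big)\,\varphi_\ve(p)\varphi_\ve(q)\,dp\,dq.$$
For $|x-y|\le4\ve$ this is $\lesssim|x-y|^{1-s}(H(x)+H(y))$; in the term with $K^s(x-y)$, integrate in $p,q$ before estimating. For $|x-y|>4\ve$, expand $K^s$ to first order and write the second factor as $X(x)-X(y)+O(\ve H(x)+\ve H(y))$. Since $p-q$ has mean zero, we get the bound $\ve^2|x-y|^{-s-1}(H(x)+H(y))$. Hence
\begin{equation}\label{HV}
\big|J_\sigma(\nu_\ve)-\langle R^s\nu,K^t_\ve*\nu\rangle_\nu\big|\lesssim\int HV\,d\nu.
\end{equation}
By \eqref{mink}, $\|H\|_{L^2(\nu)}\lesssim\ve^{s-\sigma-1}\widetilde e_\sigma(\ve)$ and $\|V\|_{L^2(\nu)}\lesssim\ve^{\sigma-s+1}\widetilde e_\sigma(\ve)$. This proves \eqref{comm}.

Next, $K_\ve^t$ is odd, so Lemma \ref{loc} gives
\begin{equation}\label{FK}
\begin{split}
\langle R^s\nu,K^t_\ve*\nu\rangle_\nu&=\frac12\iint(F(x)-F(z))\cdot K^t_\ve(x-z)\,d\nu(x)\,d\nu(z)\\
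&\lesssim\|h\|_{L^2(\nu)}\,\Big\|\int(|\cdot-z|+\ve)^{\kappa-t}\,d\nu(z)\Big\|_{L^2(\nu)}.
\end{split}
\end{equation}
Both $\sigma+2\delta-s$ and $\sigma+\kappa-t$ are at least $\delta$, so \eqref{U} follows from \eqref{mink}.
\end{proof}

\subsection{Raising the dimension}
A measure $\chi\mu$ with $\mu\in\CC(A)$ has $W_{s-\delta}(\chi\mu)<\infty$, by $s$-growth. So Proposition \ref{apriori} is a consequence of Lemma \ref{upper} and the next lemma.

\begin{lema}\label{climb}
Let $I'=[s-\delta,\sigma']\subset I$. Let $\FF$ be a family of measures on $\overline{B(0,2)}$ with uniformly bounded mass, which satisfy $W_{s-\delta}(\nu)<\infty$ and satisfy \eqref{U} for $\sigma\in I'$ with a uniform constant. If $k\in I'$, assume in addition that no sequence $(\nu_j)_{x_j,r_j}$, with $\nu_j\in\FF$, $r_j\to0$ and $B(x_j,r_j)$ heavy for $\nu_j$, converges to a flat measure. Then $\sup_{\nu\in\FF}W_{\sigma'}(\nu)<\infty$.
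\end{lema}

\begin{proof}
In this proof constants may depend on $\FF$ and $I'$.

{\em Step 1.} There is $M$ such that, if $\nu\in\FF$, $\sigma\in I'$, $M\ve\le r\le1/M$ and $B(x,r)$ is heavy for $\nu$, then
\begin{equation}\label{st1}
e^{-M}\theta^\sigma_\nu(x,r)^2\,\nu(B(x,r))\le\int_{B(x,Mr)}\int_{Mr}^{2Mr}D_{\sigma,\nu_\ve}(y,\rho)^2\,\frac{d\rho}\rho\,d\nu_\ve(y).
\end{equation}
Otherwise take counterexamples with $M\to\infty$. By \eqref{doub}, along a subsequence $\sigma$ converges to some $\sigma_\infty\in I'$ and $\nu_{x,r}$ converges to some $\lambda\ne0$. Since $\ve/r\to0$, the rescalings of $\nu_\ve$ have the same limit. Any fixed $\psi\in C_c^\infty$ is admissible at the scales in $[M,2M]$ after division by $C_\psi M^{2d}$. Hence
$$\int\big(\sigma_\infty\psi(z)+(z-y)\cdot\nabla\psi(z)\big)\,d\lambda(z)=0\quad\text{for all }y\in\supp\lambda.$$
Subtracting these identities for two points $y,y'\in\supp\lambda$, we see that $\lambda$ is translation invariant in the direction $y-y'$. So $\lambda$ is a multiple of Hausdorff measure on the affine span of its support, and this span has dimension $\sigma_\infty$. Then $\sigma_\infty=k$ and $\lambda$ is flat, which has been excluded.

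{\em Step 2.} Put $\ell=s+\alpha-\sigma\ge4\delta$. For $r\le1$,
$$r^\ell w_\nu(x,r)=r^\ell w_\nu(x,1)+\int_r^1(r/\rho)^\ell\,\theta^\sigma_\nu(x,\rho)\,\frac{d\rho}\rho.$$
In $L^2([M\ve,1],dr/r)$ this function has norm at most $C+\|\theta^\sigma_\nu(x,\cdot)\|/(4\delta)$. At radii which are not heavy, $\theta^\sigma_\nu\le\delta r^\ell w_\nu$. So those radii contribute at most $C+\frac14\|\theta_\nu^\sigma(x,\cdot)\|$ to $\|\theta^\sigma_\nu(x,\cdot)\|$, and they can be absorbed.

For heavy radii, divide \eqref{st1} by $\nu(B(x,r))$ and integrate. By \eqref{doub}, $\nu(B(x,r))\gtrsim\nu(B(y,Mr))$ when $|x-y|<Mr$. So Fubini's theorem and Lemma \ref{pos} give $\int_{M\ve}^1e_\sigma^2\,dr/r\lesssim1+J_\sigma(\nu_\ve)$. The radii in $[\ve,M\ve]$ contribute $\lesssim\widetilde e_\sigma(\ve)^2$. By \eqref{U},
\begin{equation}\label{st2}
\int_\ve^1e_\sigma(r)^2\,\frac{dr}r\lesssim\Big(1+\int_0^1r^\delta e_\sigma(r)\,\frac{dr}r\Big)^2+\widetilde e_\sigma(\ve)^2.
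\end{equation}

{\em Step 3.} Let $0<\eta\le\delta/6$, and suppose that $e_\sigma(r)=O(r^{-\eta})$ with any constant. For $r_0<1$ let $\omega(r)=\min(1,(r/r_0)^{3\eta})$. Then $T=\int_0^1e_\sigma^2\,\omega\,dr/r$ is finite. Integrate \eqref{st2} against the probability measure $d\omega(\ve)\le3\eta\,\omega(\ve)\,d\ve/\ve$. The left side becomes $T$. Since $\omega(\ve)\le\omega(r)\max(1,\ve/r)^{\delta/2}$, the Cauchy--Schwarz inequality gives
$$\int\widetilde e_\sigma^{\,2}\,d\omega\lesssim\eta\,(T+1),\qquad\Big(\int_0^1r^\delta e_\sigma\,\frac{dr}r\Big)^2\lesssim u^\delta T+C_u\quad(0<u<1).$$
Choose $\eta$ and $u$ small, independently of $\nu$ and $\sigma$. We get $T\lesssim1$, and letting $r_0\to0$ gives $W_\sigma(\nu)\lesssim1$.

The hypothesis of this step holds for $\sigma=s-\delta$. Its conclusion for $\sigma$ implies its hypothesis for all exponents in $I'\cap[\sigma,\sigma+\eta]$. So we reach $\sigma'$ in finitely many steps.
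\end{proof}

\section{If $\mu\in\CC(A)$ is close to a flat measure,\\ then it has a big rectifiable piece}\label{s5}

From now on $k\in I$.

\begin{propo}\label{flat}
If $\mu_j\in\CC(A)$ converge weakly in $B(0,3)$ to $c\HH^k|_L$, then $\liminf_j\mu_j^r(\R^d)>0$.
\end{propo}

Put $\nu_j=\chi\mu_j$ and $\nu=c\chi\HH^k|_L$. Then $\nu_j\to\nu$ weakly, and $\nu(B(0,1))>0$ by the normalization in $\CC(A)$.

\subsection{No energy is left at small scales}

\begin{lema}\label{small}
For every $\epsilon>0$ there is $r_1\in(0,1)$ such that
$$\limsup_{j\to\infty}\int\!\!\int_0^{r_1}D_{k,\nu_j}(x,r)^2\,\frac{dr}r\,d\nu_j(x)\le\epsilon.$$
\end{lema}

\begin{proof}
For $\sigma=k$ we have $b=s\le k$ and $a=t=k+1-\gamma$. Also, $\gamma=1$ if $k=s$. Therefore, for $x\in L$, formula \eqref{Q} converges absolutely for measures with a $C^3_c$ density on $L$. (Only the gradient along $L$ appears in it.) Identity \eqref{QJ} holds for $\nu$, with principal values.

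{\em Step 1.} Let $\lambda_x$ be smooth measures which depend smoothly on $x\in\R^d$, are supported in a fixed ball, and vanish on $B(x,3r_1)$. We claim that
\begin{equation}\label{cl}
\limsup_{j\to\infty}\int\!\!\int_0^{r_1}D_{k,\nu_j}^2\,\frac{dr}r\,d\nu_j\lesssim\int Q_x(\nu-\lambda_x)\,d\nu(x),
\end{equation}
with $Q_x$ taken at $\sigma=k$.

Let $\sigma<k$ be close to $k$, and let $\nu'=(\nu_j)_\ve$. Apply Lemma \ref{pos} to $\nu'-\lambda_x$, expand the quadratic form, and use \eqref{QJ}:
\begin{equation}\label{exp}
\int\!\!\int_0^{r_1}D_{\sigma,\nu'}^2\,\frac{dr}r\,d\nu'\lesssim(a-1)J_\sigma(\nu')-\iint\Psi\,d\nu'\,d\nu'+\int Q_x(\lambda_x)\,d\nu'(x).
\end{equation}
Here $\Psi(x,y)$ is the kernel of the cross term. By \eqref{Q}, it is continuous in $(\sigma,x,y)$ for $x\ne y$, and
$$\Psi(x,y)=(\gamma-1)\,v(x)\cdot K^b(y-x)+O(|x-y|^{1-a}),\qquad v(x)=(\nabla U_{\lambda_x})(x).$$
As $v$ is smooth, $|\Psi(x,y)+\Psi(y,x)|\lesssim|x-y|^{1-a}$, and $a-1\le2k-s-1<k$. Let first $\ve\to0$, then $\sigma\to k$, then $j\to\infty$. By Proposition \ref{apriori} and uniform integrability, the last two terms in \eqref{exp} converge to the corresponding terms for $\nu$.

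It remains to treat $J_\sigma(\nu')$. Since $W_\sigma(\nu_j)<\infty$, we have $\widetilde e_\sigma(\ve)\to0$. By \eqref{comm} and \eqref{FK}, the first two limits give
$$\mathcal J_j=\frac12\iint(F_j(x)-F_j(z))\cdot K^t(x-z)\,d\nu_j(x)\,d\nu_j(z),\qquad t=2k-s.$$
Now $|K^t-K^t_\ve|\lesssim\ve^{\delta/4}|\cdot|^{-t-\delta/4}$ and $k+\kappa-t\ge\delta$. So Lemma \ref{loc}, \eqref{mink} and the uniform bound for $W_{k-\delta/2}(\nu_j)$ justify these two limits. They also show that
$$\big|\mathcal J_j-\langle R^s\nu_j,K_\ve^t*\nu_j\rangle_{\nu_j}\big|\lesssim\ve^{\delta/4}\quad\text{uniformly in }j.$$
For fixed $\ve$, the last pairing tends to $\langle R^s\nu,K^t_\ve*\nu\rangle_\nu$ by uniform integrability. This in turn tends to $J_k(\nu)$ as $\ve\to0$, because $K^t_\ve$ is odd and $t<k+1$. Hence $\mathcal J_j\to J_k(\nu)$. By \eqref{QJ} for $\nu$, the right side of \eqref{exp} tends to that of \eqref{cl}. Lower semicontinuity of the left side proves the claim.

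{\em Step 2.} Let $\zeta$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For large $T$ put $\zeta_x(y)=\zeta(T^{-1}\log|y-x|)$. We show that $Q_x(\zeta_x\nu)=O(1/T)$, uniformly in $x\in L$.

Translate $x$ to $0$, write $\zeta_x\nu=\varrho\,\HH^k|_L$, and let $U$ be its potential. Then
$$|y||\nabla\varrho(y)|\lesssim\frac1T,\qquad\int_L|y|^{1-k}|\nabla\varrho|\,d\HH^k\lesssim1.$$
Since $\gamma+k=b+1$, integration by parts on $L$ gives
$$Q_0(\zeta_x\nu)=\int_L\frac{U(y)-U(0)}{|y|^\gamma}\;\frac{y\cdot\nabla\varrho(y)}{|y|^k}\,d\HH^k(y).$$
There is no boundary term at $0$, as $U-U(0)$ has mean $O(\rho^2)$ on $L\cap\partial B(0,\rho)$. So it suffices to prove that $|U(y)-U(0)|\lesssim|y|^\gamma/T$ for $y\in L$ with $|y|\le e^{-T}$. The kernel
$$E(z)=|y-z|^{1-a}-|z|^{1-a}-(a-1)\,y\cdot K^a(z)\,\mathbf 1_{|z|>|y|}$$
is integrable on $L$, with integral $0$ by translation invariance. Moreover,
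$$|\varrho(z)-\varrho(y)|\lesssim T^{-1}\big(1+\big|\log(|z|/|y|)\big|\big).$$
By scaling, $|\int_LE\varrho\,d\HH^k|\lesssim|y|^\gamma/T$. Finally, $\varrho$ is supported in $\overline{B(0,e^{-T})}$ and is even up to an error $O(|z|)$. So the term subtracted in $E$ contributes $O(|y|e^{-\gamma T})$, and the estimate follows.

{\em Step 3.} Let $\lambda_x$ be the mollification of $(1-\zeta_x)\nu$ at a scale $\ve'<e^{-2T}/2$, and let $r_1=e^{-2T}/6$. Away from $x$, the symmetrized kernel of $Q_x$ is $O(|y-z|^{1-a})$. When just one of the variables approaches $x$, its singularity also has order less than $k$. Thus $Q_x(\nu-\lambda_x)\to Q_x(\zeta_x\nu)$ as $\ve'\to0$, uniformly for $x\in\supp\nu$. Take $T$ large and then $\ve'$ small in \eqref{cl}.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
Write $\beta=\beta_{\nu_j}$, $\theta=\theta^k_{\nu_j}$, $D=D_{k,\nu_j}$ and
$$\widetilde\theta(x,r)=r^{-k}\int\phi\Big(\frac{z-x}r\Big)\,d\nu_j(z).$$
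Then $\theta(x,r)\le\widetilde\theta(x,r)\le2^k\theta(x,2r)$ and $|r\partial_r\widetilde\theta|\lesssim D$.

Given $\epsilon$, take $r_1$ from Lemma \ref{small}. We use that lemma and Lemma \ref{beta} for $r<r_1$, and weak convergence for $r\ge r_1/1000$. For large $j$ we obtain a set $G\subset B(0,1)$ with $\nu_j(G)\ge c_0$ such that, for $x\in G$,
$$\int_0^{r_1}D^2\,\frac{dr}r+\int_0^{20}\beta^2\theta\,\frac{dr}r\le\sqrt\epsilon,\qquad\widetilde\theta(x,r)\ge c_0\ \text{ for }\frac{r_1}{1000}\le r\le20.$$
Here $c_0>0$ depends only on $\nu$, provided $\epsilon$ is small. Choose $\tau\ll c_0$ and then $\epsilon\ll\tau^4$. Let $G_0$ be the set of $x\in G$ with $\widetilde\theta(x,r)>\tau$ for all $r\le20$.

For $x\in G\setminus G_0$ let $r_x<r_1/1000$ be the largest $r\le20$ with $\widetilde\theta(x,r)=\tau$. The bound on $r\partial_r\widetilde\theta$ gives $\widetilde\theta(x,r)\approx\tau$ for $r_x/100\le r\le100r_x$. Hence
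$$\theta(x,5r_x)\lesssim\tau,\qquad\theta(x,r)\gtrsim\tau\ \text{ for }r_x/10\le r\le20.$$
Take disjoint balls $B(x_i,r_{x_i})$ whose fivefold dilates cover $G\setminus G_0$. Let $z_i$ be the center of mass of $\nu_j$ on $B(x_i,r_{x_i}/10)$, and let $\rho_i=r_{x_i}/2$. The balls $B(z_i,\rho_i)$ are disjoint.

Let $\lambda=\sum\rho_i^k\delta_{z_i}$, summed over any finite set of indices. Then $\beta_\lambda(z_i,r)=0$ for $r<\rho_i$. If $r\ge\rho_i$ and $z_l\in B(z_i,r)$, then $\rho_l\le r$, so $B(x_l,r_{x_l}/10)\subset B(x_i,2r)$. The squared distance to a plane is convex, so Jensen's inequality gives $\beta_\lambda(z_i,r)^2\lesssim\tau^{-1}\beta(x_i,2r)^2$. Thus
$$\int_0^4\beta_\lambda(z_i,r)^2\,\frac{dr}r\le C\tau^{-2}\sqrt\epsilon\le1.$$
By Theorem \ref{reif}$(b)$, $\sum_i\rho_i^k\lesssim1$. Hence $\nu_j(G\setminus G_0)\le C\tau\le c_0/2$.

On $G_0$ we have $\int_0^4\beta^2\,dr/r\lesssim\sqrt\epsilon/\tau$. Theorem \ref{reif}$(a)$, applied to $\nu_j|_{G_0}$, gives a $k$-rectifiable set of $\nu_j$-measure at least $c_0/4$. \qed

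\section{If $R^s\mu$ is $\alpha$-H\"older on the support of $\mu$,\\ then $\mu^u$ has dimension at least $s+\alpha$}\label{s6}

\begin{lema}\label{lim}
Let $\FF$ be the family of weak limits of sequences $\chi\mu_j$, where $\mu_j\in\CC(A)$ and $\mu_j^r(\R^d)\to0$. Then $\sup_{\nu\in\FF}W_{\sigma_1}(\nu)<\infty$.
\end{lema}

\begin{proof}
We check the hypotheses of Lemma \ref{climb} with $I'=I$. By Proposition \ref{apriori}, $W_{s-\delta}(\chi\mu_j)$ is bounded, and hence so is the factor $\|h\|_{L^2}$ in \eqref{FK}. For fixed $\ve$, all the other quantities in \eqref{HV} and \eqref{FK} which are needed to bound $J_\sigma$ converge under weak convergence, since $|x-y|^{1-s}$ is uniformly integrable. So each $\nu\in\FF$ has $W_{s-\delta}(\nu)<\infty$ and satisfies \eqref{U}, with a uniform constant.

Suppose that blow-ups of members of $\FF$ at heavy balls $B_j=B(x_j,r_j)$, with $r_j\to0$, converge to a flat measure. By a diagonal choice, there are $\mu_j\in\CC(A)$ such that $\nu_j=\chi\mu_j$ has the following properties: $(\nu_j)_{x_j,r_j}$ converges to a flat measure,
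$$\theta^{s+\alpha}_{\nu_j}(x_j,r_j)\gtrsim w_{\nu_j}(x_j,r_j),\qquad\text{and}\qquad\mu_j^r(\R^d)/\nu_j(B_j)\to0.$$
In particular $\sup_{B_j}\chi\gtrsim r_j^{s+1}$. Since $N>s+1$, the points $x_j$ lie in $B(0,2)$ for large $j$, and $\dist(x_j,\partial B(0,2))/r_j\to\infty$. So $\chi(x_j+r_j\,\cdot)/\chi(x_j)\to1$ locally uniformly, and $(\mu_j)_{x_j,r_j}$ has the same flat limit.

By \eqref{chi}, $\chi(x_j)\lesssim\chi(y)+|x_j-y|^{s+1}$. Hence
$$\chi(x_j)\,w_{\mu_j}(x_j,r_j)\lesssim w_{\nu_j}(x_j,r_j)\lesssim\chi(x_j)\,\theta_{\mu_j}^{s+\alpha}(x_j,r_j).$$
By Lemma \ref{resc}, the measures $(\mu_j)_{x_j,r_j}|_{B(0,4)}$ belong to a fixed class $\CC(A')$. Their rectifiable mass tends to $0$, which contradicts Proposition \ref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(b)$]
By the differentiation theorem and Egorov's theorem, it suffices to work on a compact set $Z\subset\Omega$ on which $\mu^r(B(z,r))/\mu(B(z,r))\to0$ uniformly. Write $w=w_\mu$ and $Z_r=\{x:\dist(x,Z)\le2r\}$.

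Let $B(x,r)$ be a small heavy ball with $x\in Z_r$. By Lemma \ref{resc}, $\mu_{x,r}|_{B(0,4)}$ lies in a fixed class $\CC(A)$. By \eqref{doub}, its rectifiable mass tends to $0$ with $r$, uniformly in $x$. Lemma \ref{lim} and weak compactness give a constant $C_0$ with the following property: for each $\Lambda>2$, if $r$ is small enough, then
$$\int_{B(0,1)}\int_{1/\Lambda}^{1/2}\theta^{\sigma_1}_{\mu_{x,r}}(y,v)^2\,\frac{dv}v\,d\mu_{x,r}(y)\le C_0.$$
Since $\theta^{s+\alpha}(y,v)=v^{-4\delta}\theta^{\sigma_1}(y,v)$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{hv}
\int_{B(x,r)}w(y,\rho)^2\,d\mu(y)\lesssim\Big(\frac r\rho\Big)^{8\delta}w(x,r)^2\,\mu(B(x,r))\quad\text{for }\frac r\Lambda\le\rho\le r.
\end{equation}
Here and below, the implicit constants do not depend on $\Lambda$.

Let $P(r)=\int_{Z_r}w(y,r)^2\,d\mu(y)$. We claim that $P(r/\Lambda)\lesssim\Lambda^{8\delta}P(r)$ for small $r$. At radii which are not heavy, $-\rho\,\partial_\rho\log w(x,\rho)\le\delta$. So if $x\in Z_{r/\Lambda}$ has no heavy radius in $[r/\Lambda,r]$, then $w(x,r/\Lambda)\le\Lambda^\delta w(x,r)$.

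Otherwise, choose a heavy radius $u\in[r/\Lambda,r]$ larger than half the supremum of such radii. Then $w(x,u)\lesssim(r/u)^\delta w(x,r)$, $x\in Z_u$, and $B(x,u)\subset Z_r$. By \eqref{hv},
$$\int_{B(x,u)}w(y,r/\Lambda)^2\,d\mu(y)\lesssim\Lambda^{8\delta}w(x,r)^2\mu(B(x,u))\lesssim\Lambda^{8\delta}\int_{B(x,u)}w(y,r)^2\,d\mu(y).$$
The claim follows from the Besicovitch covering theorem.

Fix $\Lambda$ so large that $P(r/\Lambda)\le\Lambda^{9\delta}P(r)$ for all small $r$. With $r_i=\Lambda^{-i}$ we get $P(r_i)=O(r_i^{-9\delta})$, and so
$$\mu\big(\{x\in Z:\ w(x,r_i)>r_i^{-5\delta}\}\big)=O(r_i^\delta).$$
By the Borel--Cantelli lemma, $w(x,r)=O(r^{-5\delta})$ for $\mu$-a.e.\ $x\in Z$. As $\mu(B(x,r))\lesssim r^{s+\alpha}w(x,r)$, the theorem follows.
\end{proof}

\begin{thebibliography}{JNRT}

\bibitem[CLL]{CLL} L. Chen, H. Liu and H. Liu, {\em Rigidity of reflectionless Riesz measures and Sobolev estimates for Riesz transforms on Lipschitz graphs}, arXiv:2609.32179.

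\bibitem[DT]{DT} D. D\c{a}browski and X. Tolsa, {\em The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem}, arXiv:2402.08615.

\bibitem[DS]{DS} G. David and S. Semmes, {\em Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[ENV]{ENV} N. Edelen, A. Naber and D. Valtorta, {\em Quantitative Reifenberg theorem for measures}, arXiv:1612.08052.

\bibitem[Ei]{Ei} S. Eilertsen, {\em On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian}, Ark. Mat. 38 (2000).

\bibitem[JN]{JN} B. Jaye and F. Nazarov, {\em Reflectionless measures for Calder\'on--Zygmund operators II: Wolff potentials and rectifiability}, arXiv:1507.08329.

\bibitem[JNRT]{JNRT} B. Jaye, F. Nazarov, M. C. Reguera and X. Tolsa, {\em The Riesz transform of codimension smaller than one and the Wolff energy}, arXiv:1602.02821.

\bibitem[JNT]{JNT} B. Jaye, F. Nazarov and X. Tolsa, {\em The measures with an associated square function operator bounded in $L^2$}, Adv. Math. 339 (2018).

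\bibitem[MT]{MT} A. Mas and X. Tolsa, {\em Variation for the Riesz transform and uniform rectifiability}, arXiv:1109.0466.

\bibitem[MMV]{MMV} P. Mattila, M. Melnikov and J. Verdera, {\em The Cauchy integral, analytic capacity, and uniform rectifiability}, Ann. of Math. 144 (1996).

\bibitem[MP]{MP} P. Mattila and D. Preiss, {\em Rectifiable measures in $\R^n$ and existence of principal values for singular integrals}, J. London Math. Soc. 52 (1995).

\bibitem[NV]{NV} A. Naber and D. Valtorta, {\em Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

\bibitem[NTV]{NTV} F. Nazarov, X. Tolsa and A. Volberg, {\em On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1}, Acta Math. 213 (2014).

\bibitem[OA]{OA} OpenAI, {\em Riesz transforms and uniform rectifiability in higher codimension}, preprint (2026), github.com/openai/math.

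\bibitem[PT]{PT} L. Prat and X. Tolsa, {\em Non-existence of reflectionless measures for the $s$-Riesz transform when $0<s<1$}, arXiv:1502.01483.

\bibitem[To1]{To1} X. Tolsa, {\em Principal values for Riesz transforms and rectifiability}, J. Funct. Anal. 254 (2008).

\bibitem[To2]{To2} X. Tolsa, {\em New criteria for the rectifiability of Radon measures in terms of Riesz transforms}, arXiv:2512.14534.

\bibitem[To3]{To3} X. Tolsa, {\em Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

\bibitem[W]{W} G. S. Weiss, {\em A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\end{thebibliography}

\end{document}
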